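\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prp}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{crl}[lem]{Corollary}
\newtheorem{defi}[lem]{Definition}
\newtheorem{nota}[lem]{Notation}
\newtheorem{rque}[lem]{Remark}
\newtheorem{exe}[lem]{Example}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\G{\mathbb{G}}
\newcommand\F{\mathbb{F}}
\newcommand\W{\mathbb{W}}
\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cH{\mathcal{H}}
\newcommand\cG{\mathcal{G}}
\newcommand\ot{\otimes}
\newcommand\cb{\mathrm{cb}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Free wreath products by arbitrary actions]{Free wreath products by arbitrary quantum actions: the monoidal category and the Cowling--Haagerup constant}
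\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the irreducible representations and the fusion rules of the free wreath product $\G\wr_*\F$ for every compact quantum group $\G$ and every action of a compact quantum group $\F$ on a finite dimensional $C^*$-algebra. The representation category is a corner of a free product of $2$-categories. This rests on a decomposition of a matrix algebra over $C_r(\G\wr_*\F)$ as an amalgamated free product. We then prove that the Cowling--Haagerup constant of the dual of $\G\wr_*\F$ is the maximum of the constants of $\widehat\G$ and $\widehat\F$. As a special case, free products of discrete groups and of discrete quantum groups preserve weak amenability, whatever the constants of the factors.
\end{abstract}

\maketitle

\section*{Introduction}

Soon after Woronowicz defined compact quantum groups \cite{Wor87}, Wang's free products \cite{Wan95} and quantum permutation groups $S_N^+$ \cite{Wan98} supplied examples very different from deformations of Lie groups. Bichon \cite{Bic04} combined the two constructions into the free wreath product $\G\wr_*S_N^+$, which describes the quantum symmetries of $N$ copies of a connected graph.

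Its fusion rules were found by Banica and Vergnioux \cite{BV09} for duals of cyclic groups and by Lemeux \cite{Lem14} for all group duals. Lemeux and Tarrago \cite{LT16} treated every compact matrix quantum group $\G$ of Kac type. Their main theorem says that, for $N\ge4$, $\G\wr_*S_N^+$ is monoidally equivalent to a compact quantum group whose dual is a subgroup of $\widehat\G*\widehat{SU_q(2)}$. Fima and Pittau \cite{FP16} removed the Kac assumption and replaced $S_N^+$ by a quantum automorphism group. Tarrago and Wahl \cite{TW18} allowed any faithful, centrally ergodic action preserving the Markov trace, and related the construction to free products of planar algebras. Valvekens \cite{Val20} restated their result in terms of free products of $2$-categories. Finally, Fima and Troupel \cite{FT25} defined $\G\wr_*\F$ for an arbitrary action of $\F$ on a finite dimensional $C^*$-algebra. They studied its operator algebras without using representation theory. Qiu \cite{Qiu26} has since described the intertwiners for a family of examples built from classical groups.

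One of the main uses of these descriptions is to prove approximation properties. Exactness and the Haagerup property are now well understood \cite{FT24,FT25}, but weak amenability is not. In \cite{LT16,FP16,TW18} it is obtained through the central ACPAP of \cite{DFY14}, which forces the Cowling--Haagerup constant $\Lambda_\cb$ to be $1$. The same restriction appears for ordinary free products. Bo\.zejko and Picardello \cite{BP93} treated amenable factors, Ricard and Xu \cite{RX06} groups with $\Lambda_\cb=1$, and Freslon \cite{Fre12} quantum groups with $\Lambda_\cb=1$. For larger constants there are special cases, such as Vergara's theorem on the free product of an amenable group and a hyperbolic group \cite{Ver21}. To our knowledge, it was not known whether the free product of two weakly amenable groups is weakly amenable.

In this article $\G$ and $\F$ are arbitrary, and the action need not be faithful, ergodic or trace preserving. We answer the following questions.
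\begin{itemize}
\item What is the representation category of $\G\wr_*\F$?

\emph{It is a corner of the free product of $\Rep(\G)$ with the $2$-category of $\F$-equivariant bimodules, and the irreducible representations are indexed by reduced words} (see Theorem \ref{words} and Corollary \ref{freeprod}).

\item If $\widehat\G$ and $\widehat\F$ are weakly amenable, is the dual of $\G\wr_*\F$ weakly amenable?

\emph{It is, and more precisely} (see Theorem \ref{main})
\[\Lambda_\cb\big(\widehat{\G\wr_*\F}\big)=\max\big(\Lambda_\cb(\widehat\G),\Lambda_\cb(\widehat\F)\big).\]
\end{itemize}
The second answer has two consequences (see Corollaries \ref{perm} and \ref{groups}).
\begin{itemize}
\item The duals of $\G$ and of $\G\wr_*S_N^+$ always have the same constant.
\item For discrete groups, $\Lambda_\cb(\Gamma_1*\Gamma_2)=\max(\Lambda_\cb(\Gamma_1),\Lambda_\cb(\Gamma_2))$. This also holds with amalgamation over a finite subgroup.
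\end{itemize}

Both answers use a decomposition of a matrix algebra over $C_r(\G\wr_*\F)$ as a single amalgamated free product (Theorem \ref{reduced}). It is a variant of the decompositions of Fima and Troupel \cite{FT24,FT25}, arranged so that all the maps are equivariant. The main new ingredient is Proposition \ref{taming}. It replaces a bounded approximate identity of multipliers by convex combinations whose free products are bounded by the same constant. The convexity argument used there is the one producing quasicentral approximate units \cite{Arv77}. We also use a shift on the Fock space in the manner of Haagerup and M\"oller \cite{HM12}, and the truncation by word length of Ricard and Xu \cite{RX06}.

Section 1 contains preliminaries, and Section 2 explains the analytic argument on classical groups. The decomposition is proved in Section 3 and applied to the monoidal category in Section 4. Section 5 deals with completely bounded maps on free products, and Section 6 with weak amenability.

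\section{Preliminaries}

\subsection{Amalgamated free products}\label{afp}
Let $D$ be a finite dimensional $C^*$-algebra with a faithful tracial state $\tau$. Given a unital inclusion $D\subset A$ with a faithful conditional expectation $E$, we view $A$ as acting on $H=L^2(A,\tau\circ E)$, with cyclic vector $\Omega$. Another faithful state on $D$ would give an equivalent norm. The space $H$ is also a right Hilbert $D$-module for $\langle a\Omega,b\Omega\rangle_D=E(a^*b)$. Its adjointable operators are the bounded operators commuting with the right action. We write $e$ for the projection onto $D\Omega$, and $H^\circ=(1-e)H$.

Let $(A_i,E_i)$, $i=1,2$, be two such inclusions. Let $\cA_i\subset A_i$ be dense $*$-subalgebras containing $D$, and $\cA_i^\circ=\cA_i\cap\ker E_i$. The algebraic amalgamated free product is
\[\cA=\cA_1*_D\cA_2=D\oplus\bigoplus_{m\ge1}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_m}\cA_{i_1}^\circ\ot_D\dots\ot_D\cA_{i_m}^\circ .\]
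Products $a_1\cdots a_m$ with $a_s\in\cA_{i_s}^\circ$ and $i_s\ne i_{s+1}$ are called \emph{reduced}. We denote by $P_m$ the projection onto the summands of length $m$, and put $E=P_0$. The reduced amalgamated free product $A$ is the completion of $\cA$ acting on the Fock module
\[\cH=D\Omega\oplus\bigoplus_{m\ge1}\ \bigoplus_{i_1\ne i_2\ne\dots\ne i_m}H_{i_1}^\circ\ot_D\dots\ot_DH_{i_m}^\circ .\]
Equivalently, it is the completion in the GNS representation of $\phi\circ E$, for any faithful state $\phi$ on $D$. It contains $A_i$, and there is a conditional expectation $E_{A_i}:A\to A_i$ killing the reduced products which are not in $\cA_i^\circ$; see \cite[Section 4.7]{BO08}.

If $T_i:\cA_i\to\cA_i$ are $D$-bimodule maps with $T_iE_i=E_iT_i=E_i$, then $T_1*T_2:\cA\to\cA$ denotes the map which fixes $D$ and sends a reduced product $a_1\cdots a_m$ to $T_{i_1}(a_1)\cdots T_{i_m}(a_m)$. For a linear map $T$ between $*$-algebras we put $T^\dagger(a)=T(a^*)^*$. Note that $\|T^\dagger\|_\cb=\|T\|_\cb$.

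\subsection{Quantum groups and multipliers}
We refer to \cite{NT13} for compact quantum groups. We write $\Pol(\G)\subset C_r(\G)$ for the Hopf $*$-algebra and the reduced $C^*$-algebra of $\G$, $h$ for the Haar state and $\varepsilon$ for the counit. All norms on $\Pol(\G)$ are the reduced ones. The elements of $\Pol(\G)$ are analytic for the modular group of $h$, so they act boundedly on $L^2(\G)$ by right multiplication.

\begin{defi}
A \emph{multiplier} is a linear map $\theta:\Pol(\G)\to\Pol(\G)$ with $\Delta\theta=(\theta\ot\id)\Delta$. The constant $\Lambda_\cb(\widehat\G)\in[1,\infty]$ is the infimum of the numbers $C$ for which there is a net of finite rank multipliers with $\|\theta_\nu\|_\cb\le C$, converging pointwise to the identity. One says that $\widehat\G$ is \emph{weakly amenable} if $\Lambda_\cb(\widehat\G)<\infty$.
\end{defi}

A multiplier satisfies $\theta=(\varepsilon\theta\ot\id)\Delta$. Thus it is given by matrices $(a_\alpha)_{\alpha\in\Irr(\G)}$ through $(\id\ot\theta)(\alpha)=(a_\alpha\ot1)\alpha$, and it has finite rank when this family is finitely supported. So this is the usual definition \cite{Fre12}. Multipliers are not assumed to be central.

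\begin{lem}\label{L2}
A completely bounded multiplier $\theta$ has norm at most $\|\theta\|_\cb$ on $L^2(\G)$.
\end{lem}
\begin{proof}
Since $\alpha$ is unitary, $\|a_\alpha\|\le\|\theta\|_\cb$. By the orthogonality relations, $h(\alpha_{kl}\alpha_{ij}^*)$ is $\delta_{ki}$ times a number depending only on $\alpha,j,l$, and inequivalent representations are orthogonal. As $\theta$ acts on the first index only, it has norm at most $\|\theta\|_\cb$ for the norm $h(xx^*)^{1/2}$. Apply this to the multiplier $\theta^\dagger$.
\end{proof}

\subsection{Free wreath products}
We fix compact quantum groups $\G$, $\F$ and an action $\beta:B\to B\ot\Pol(\F)$ on a finite dimensional $C^*$-algebra. Averaging a faithful state gives a faithful invariant state $\psi$ on $B$. The following is the construction of \cite{FT25}, with trivial amalgam.

\begin{defi}
For $\W=\G\wr_*\F$, the algebra $\Pol(\W)$ is the universal unital $*$-algebra generated by $\Pol(\F)$ and by the coefficients of a unital $*$-homomorphism $\rho:\Pol(\G)\to B\ot\Pol(\W)$ whose range commutes with $\beta(B)$. Its coproduct extends that of $\F$ and satisfies
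\begin{equation}\label{cop}
(\id\ot\Delta)\rho(a)=\sum(\rho(a_{(1)})\ot1)\,(\beta\ot\id)(\rho(a_{(2)})).
\end{equation}
\end{defi}

For $B=\C^N$ and $\F=S_N^+$ this is Bichon's definition, and for $B=\C$ it is Wang's free product. By universality there is a $*$-homomorphism onto $\Pol(\F)$ which fixes $\Pol(\F)$ and sends $\rho(a)$ to $\varepsilon(a)1$. Hence $\Pol(\F)\subset\Pol(\W)$. There is also a $*$-homomorphism $\pi:\Pol(\W)\to\Pol(\G)$ with $\pi=\varepsilon$ on $\Pol(\F)$ and $(\id\ot\pi)\rho(a)=1\ot a$.

For $\alpha\in\Rep(\G)$, with orthonormal basis $(e_j)$ of $H_\alpha$, formula \eqref{cop} shows that
\begin{equation}\label{ralpha}
e_j\ot b\mapsto\sum_ie_i\ot\rho(\alpha_{ij})\beta(b)
\end{equation}
defines a representation $r(\alpha)$ of $\W$ on $H_\alpha\ot L^2(B,\psi)$. It is unitary, being the product of $(\id\ot\rho)(\alpha)$ and the unitary implementing $\beta$. The coefficients of the $r(\alpha)$ and of the representations of $\F$ generate $\Pol(\W)$ as an algebra. This is why $\W$ is a compact quantum group.

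\section{Free products of classical groups}

This section is a guide to Section \ref{seccb} and is not used in the proofs. Let $\varphi$ be a function on $\Gamma_1\cup\Gamma_2\subset\Gamma_1*\Gamma_2$ with $\varphi(1)=1$, and extend it multiplicatively along reduced words to a function $\Phi$. Put $k(g,g')=\varphi(g^{-1}g')-\varphi(g^{-1})\varphi(g')$ if $g,g'$ lie in the same factor, and $k(g,g')=0$ otherwise. For reduced words $x,y$, the contributions of the common prefix telescope and give
\[\Phi(x^{-1}y)=\Phi(x^{-1})\Phi(y)+\sum_j\mathbf 1_{\{x_{<j}=y_{<j}\}}\,k(x_j,y_j)\,\Phi(x_{>j}^{-1})\,\Phi(y_{>j}).\]
If $\varphi$ is positive definite on each factor, then so is $k$, and one recovers Bo\.zejko's theorem \cite{Boz86} that $\Phi$ is positive definite. More generally, suppose that $k(g,g')=\langle\xi(g),\eta(g')\rangle$ with
\[\|\xi(g)\|^2\le K(1-|\varphi(g^{-1})|^2),\qquad\|\eta(g)\|^2\le K(1-|\varphi(g)|^2),\qquad K\ge1.\]
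Since $|\Phi(y)|^2+\sum_j(1-|\varphi(y_j)|^2)|\Phi(y_{>j})|^2=1$, the Herz--Schur norm of $\Phi$ is then at most $K$.

A bound $C$ on the Herz--Schur norm of $\varphi$ makes $\xi$ and $\eta$ bounded, but not small where $\varphi$ is close to $1$. To gain this, we take for $\varphi$ the mean of a long sequence of multipliers, each of them almost equal to $1$ on the supports of the preceding ones, and almost invariant under translation by these supports. If $\varphi(g)$ is close to $t$, a proportion $t$ of the multipliers contributes nothing to $\|\xi(g)\|^2$. The others contribute $C(1-t)$, and the variance of the sequence contributes $t(1-t)$. The total is at most $C(1-t^2)$, as required.

\section{The reduced algebra of $\G\wr_*\F$}

\begin{nota}
We embed $B=\bigoplus_\kappa M_{n_\kappa}$ block diagonally in $M_n$, where $n=\sum n_\kappa$, and denote by $z_\kappa$ its minimal central projections. We put
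\begin{gather*}
\cA=M_n\ot\Pol(\W),\qquad\cA_1=M_n\ot\Pol(\F)\subset A_1=M_n\ot C_r(\F),\\
D=\bigoplus_\kappa(z_\kappa\ot1)\beta(B)\subset\cA_1,\qquad\cA_2=D\ot\Pol(\G)\subset A_2=D\ot C_r(\G).
\end{gather*}
We write $\nabla=\id\ot\Delta:\cA\to\cA\ot\Pol(\W)$. A linear map $T$ is called \emph{equivariant} if $\nabla T=(T\ot\id)\nabla$.
\end{nota}

The algebra $D$ is a finite dimensional $C^*$-algebra, $\nabla(D)\subset D\ot\Pol(\F)$, and $D$ commutes with the range of $\rho$. So $d\ot a\mapsto d\rho(a)$ is a $*$-homomorphism $\cA_2\to\cA$.

\begin{lem}\label{algebraic}
The maps $\cA_1\to\cA$ and $\cA_2\to\cA$ identify $\cA$ with $\cA_1*_D\cA_2$.
\end{lem}
\begin{proof}
Their ranges generate $\cA$. Let $f_i:\cA_i\to\mathcal Q$ be unital $*$-homomorphisms which agree on $D$. Using the matrix units in $f_1(M_n)$, write $\mathcal Q=M_n\ot\mathcal Q_0$ and $f_1=\id\ot f$. The elements $f_2(1\ot a)$ commute with each $z_\kappa\ot1$, so they lie in $B\ot\mathcal Q_0$. They also commute with $(\id\ot f)\beta(B)$. Hence $f$ extends to $\tilde f:\Pol(\W)\to\mathcal Q_0$ with $(\id\ot\tilde f)\rho(a)=f_2(1\ot a)$, and $\id\ot\tilde f$ extends $f_1$ and $f_2$.
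\end{proof}

In \eqref{cop}, the last factor lies in $D\ot\Pol(\W)$. It follows that $\nabla(\cA_2)\subset\cA_2\ot\Pol(\W)$, and that $\id_D\ot\theta$ is equivariant on $\cA_2$ for every multiplier $\theta$ of $\G$. In particular, the conditional expectation $E_2=\id_D\ot h$ is equivariant. On $\cA_1$ we need an averaging operation.

\begin{lem}\label{average}
There is a basis $(d_k)$ of $D$ with $\sum d_kd_k^*=1$ such that, for every linear map $T:\cA_1\to\cA_1$,
\[T^\natural(x)=\sum_{k,l}d_k\,T(d_k^*xd_l)\,d_l^*\]
is a $D$-bimodule map with $\|T^\natural\|_\cb\le\|T\|_\cb$, and is equivariant if $T$ is. Moreover, there is a faithful conditional expectation $E_1:A_1\to D$ which is equivariant on $\cA_1$.
\end{lem}
\begin{proof}
The state $\phi=\tr\ot h$ on $A_1$ is faithful and $\nabla$-invariant. Let $(c_k)$ be an orthonormal basis of $D$ for $\phi(x^*y)$. Then $\nabla(c_k)=\sum_lc_l\ot v_{lk}$ with $v$ a unitary representation of $\F$. Expanding in this basis gives
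\begin{equation}\label{central}
\sum_kdc_k\ot c_k^*=\sum_kc_k\ot c_k^*d\qquad(d\in D).
\end{equation}
So $z=\sum c_kc_k^*$ is central in $D$. It is invertible, and $\nabla(z)=z\ot1$ because $vv^*=1$. The elements $d_k=z^{-1/2}c_k$ satisfy $\sum d_kd_k^*=1$, the relation \eqref{central}, and $\nabla(d_k)=\sum_ld_l\ot v_{lk}$. The first property gives the norm estimate and the second gives bimodularity. If $T$ is equivariant, then
\[\nabla T^\natural(x)=\sum_{k,l}\nabla(d_k)\,(T\ot\id)\big(\nabla(d_k)^*\nabla(x)\nabla(d_l)\big)\,\nabla(d_l)^*.\]
The map $T\ot\id$ is bimodular over $1\ot\Pol(\F)$, so the coefficients of $v$ cancel on each side by $vv^*=1$. What remains is $(T^\natural\ot\id)\nabla(x)$.

Now let $\Phi=(\phi(\cdot)1)^\natural$, an equivariant completely positive $D$-bimodule map $A_1\to D$. We have $\Phi(x^*x)=(\id\ot\phi)(y^*y)$ with $y=\sum_ld_l^*\ot xd_l$. If this vanishes, then $xd_l=0$ for all $l$, so $x=0$. Thus $\Phi$ is faithful, and $\Phi(1)$ is central, invertible and invariant. Put $E_1=\Phi(1)^{-1}\Phi$.
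\end{proof}

\begin{thm}\label{reduced}
Let $E:\cA\to D$ be the free product of $E_1$ and $E_2$, and let $\phi=\tr\ot h$. Then $\phi\circ E=\omega\ot h$ for a faithful state $\omega$ on $M_n$, and
\[M_n\ot C_r(\W)=(A_1,E_1)*_D(A_2,E_2).\]
\end{thm}
\begin{proof}
Since $E_i$ is equivariant, $\nabla(\cA_i^\circ)\subset\cA_i^\circ\ot\Pol(\W)$. As $\nabla$ is multiplicative, it preserves each summand in the decomposition of $\cA_1*_D\cA_2$. So $E$ is equivariant, and $(\phi E\ot\id)\nabla(x)=\phi E(x)1$. Applying $h$ to this identity gives $\phi E(m\ot y)=\omega(m)h(y)$, where $\omega(m)=\phi E_1(m\ot1)$ is faithful. The two algebras in the statement are both the completion of $\cA$ in the GNS representation of this state.
\end{proof}

\section{The monoidal category of free wreath products}

Write $B=\bigoplus_{s\in\Sigma}B_s$, where the units of the $B_s$ are the minimal invariant central projections of $B$, and put $B_0=\C$. For $s,t\in\{0\}\sqcup\Sigma$, let $\cE(\F)_{st}$ be the category of finite dimensional equivariant Hilbert $B_s$-$B_t$-bimodules. An object is a right Hilbert $B_t$-module $Y$, with a unital $*$-representation of $B_s$ and a coaction $\nabla_Y:Y\to Y\ot\Pol(\F)$, such that
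\[\nabla_Y(byb')=\beta(b)\nabla_Y(y)\beta(b'),\qquad\langle\nabla_Yy,\nabla_Yy'\rangle=\beta(\langle y,y'\rangle).\]
Morphisms are the equivariant bimodule maps. With the relative tensor product, these categories form a rigid $C^*$-$2$-category $\cE(\F)$ with irreducible units $B_s$. It is the $2$-category of bimodules over the $Q$-systems $B_s$ in $\Rep(\F)$; see \cite{NY18}. In particular it is semisimple, Frobenius reciprocity holds, and $\cE(\F)_{00}=\Rep(\F)$.

Since $\Pol(\F)\subset\Pol(\W)$, the quantum group $\W$ also acts on $B$, and $\cE(\F)$ is a full sub-$2$-category of $\cE(\W)$. For $s\in\Sigma$ and $\alpha\in\Rep(\G)$, let $\alpha^{(s)}$ be the bimodule $H_\alpha\ot B_s$ with the coaction \eqref{ralpha}. It is equivariant because $\rho(\alpha_{ij})$ commutes with $\beta(B)$. As $\rho$ is a $*$-homomorphism, $\alpha\mapsto\alpha^{(s)}$ is a unitary tensor functor $\Rep(\G)\to\cE(\W)_{ss}$.

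\begin{defi}
An \emph{$\F$-letter} is a class of irreducible objects of $\cE(\F)$ other than the units. A \emph{$\G$-letter} is a symbol $\alpha^{(s)}$ with $s\in\Sigma$ and $\alpha\in\Irr(\G)$ nontrivial. A \emph{reduced word} is a composable sequence of letters of alternating types. We use the same symbol for a word and for the tensor product of its letters, the empty word at $s$ being $B_s$.
\end{defi}

\begin{lem}\label{nofix}
If $w$ is a nonempty reduced word from $s$ to $s$, then $\Hom(B_s,w)=0$ in $\cE(\W)$.
\end{lem}
\begin{proof}
Assume first that $s\in\Sigma$. Then all the letters of $w$ are $B$-bimodules, since an intermediate index is always adjacent to a $\G$-letter. For a $\W$-equivariant $B$-bimodule $Y$ and a $B$-bimodule map $f:Y\to M_n$, put $\hat f=(f\ot\id)\nabla_Y:Y\to\cA$. This map is equivariant, and $\hat f(byb')=\beta(b)\hat f(y)\beta(b')$. Let $\mathcal C(Y)$ be the span of the ranges of all the $\hat f$. We make three observations.

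(a) \emph{$\mathcal C(Y\ot_BZ)$ lies in the span of $\mathcal C(Y)\mathcal C(Z)$.} The irreducible $B$-bimodules are the $z_\kappa M_nz_{\kappa'}$, and multiplication is an isomorphism
\[z_\kappa M_nz_{\kappa'}\ot_Bz_{\kappa'}M_nz_{\kappa''}\to z_\kappa M_nz_{\kappa''}.\]
So any bimodule map $Y\ot_BZ\to M_n$ is a sum of maps $y\ot y'\mapsto f(y)g(y')$. Such a map gives the elements $\hat f(y)\hat g(y')$.

(b) \emph{If $Y$ is an $\F$-letter, then $\mathcal C(Y)\subset\cA_1^\circ$.} Clearly $\mathcal C(Y)\subset\cA_1$. The map $E_1\hat f:Y\to D$ is an equivariant bimodule map, where $B$ acts on $D$ through $\beta$. Each summand $(z_\kappa\ot1)\beta(B)$ of $D$ is a nonzero quotient of one of the irreducible units $B_t$, hence isomorphic to it. So $E_1\hat f=0$ by Schur's lemma.

(c) \emph{If $Y=\alpha^{(t)}$ is a $\G$-letter, then $\mathcal C(Y)\subset\cA_2^\circ$.} We have $f(e_i\ot b)=c_ib$ with $c_i\in B'\cap M_n$, which is the centre of $B$. So $\hat f(e_j\ot b)=\sum_i(c_i\ot1)\beta(b)\rho(\alpha_{ij})$, and $h(\alpha_{ij})=0$.

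Together these give $E(\mathcal C(w))=0$. If $B_s$ were a summand of $w$, the projection $w\to B_s\subset M_n$ would show that $\mathcal C(w)$ contains the nonzero subspace $\beta(B_s)$ of $D$. This is a contradiction.

Now let $s=0$. The claim is clear if $w$ is a single letter. Otherwise $w=Xw'X'$, where $X,X'$ are $\F$-letters and $w'$ begins and ends with $\G$-letters. By Frobenius reciprocity, $\Hom(B_0,w)\cong\Hom(\overline X\,\overline{X'},w')$. Each irreducible summand $Y$ of $\overline X\,\overline{X'}$ is a unit or an $\F$-letter. So $\overline Yw'$ is a nonempty reduced word based at a point of $\Sigma$, and $\Hom(Y,w')=0$ by the first case.
\end{proof}

\begin{thm}\label{words}
The reduced words are irreducible and pairwise inequivalent, and every irreducible object of $\cE(\W)$ is equivalent to one of them. In particular, $\Irr(\G\wr_*\F)$ consists of $\Irr(\F)$ and of the representations
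\[X\ot_B\alpha_1^{(s_1)}\ot_BY_1\ot_B\dots\ot_BY_{k-1}\ot_B\alpha_k^{(s_k)}\ot_BX'\qquad(k\ge1),\]
where $X\in\cE(\F)_{0s_1}$, $Y_j\in\cE(\F)_{s_js_{j+1}}$ and $X'\in\cE(\F)_{s_k0}$ are $\F$-letters, and the $\alpha_j\in\Irr(\G)$ are nontrivial.

The conjugate of a word is obtained by reversing it and conjugating its letters. For composable words $vx$ and $yw$, with $x,y$ letters, $vx\ot yw$ is the concatenation if $x$ and $y$ have different types. Otherwise,
\begin{equation}\label{fusion}
vx\ot yw=\bigoplus_zN_{xy}^z\,vzw\ \oplus\ \delta_{\bar x,y}\,(v\ot w),
\end{equation}
where $z$ runs over the letters of that type and $N_{xy}^z$ is the multiplicity in $\cE(\F)$ or in $\Rep(\G)$.
\end{thm}
\begin{proof}
The rules for conjugates and tensor products follow from the corresponding rules in $\cE(\F)$ and $\Rep(\G)$.

We show that $\dim\Hom(v,w)=\delta_{v,w}$ for reduced words with the same endpoints, by induction on the length. By Frobenius reciprocity, this dimension is the multiplicity of the unit in $\bar v\ot w$. If one word is empty, or if the first letters have different types, then $\bar vw$ is reduced and Lemma \ref{nofix} applies. Otherwise write $v=xv'$ and $w=yw'$. By \eqref{fusion}, $\bar v\ot w$ is the sum of $\delta_{x,y}(\overline{v'}\ot w')$ and of nonempty reduced words. Lemma \ref{nofix} gives $\dim\Hom(v,w)=\delta_{x,y}\dim\Hom(v',w')$.

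It follows that the class of direct sums of reduced words is closed under subobjects. By \eqref{fusion} it is closed under tensor products. Let $X_s\in\cE(\F)_{0s}$ and $X_s'\in\cE(\F)_{s0}$ be $B_s$ itself, the scalar product of $X_s'$ being given by $\psi$. Then $r(\alpha)\cong\bigoplus_{s\in\Sigma}X_s\ot\alpha^{(s)}\ot X_s'$. So the class contains the $r(\alpha)$ and $\Rep(\F)$, hence all of $\Rep(\W)$. Finally, any $Y\in\cE(\W)_{st}$ is a quotient of $B_s\ot Y\ot B_t=X_s'\ot U\ot X_t$, where $U=X_s\ot Y\ot X_t'\in\Rep(\W)$ and $X_0=X_0'=\C$.
\end{proof}

Two rigid $C^*$-$2$-categories sharing a set of $0$-cells have a free product \cite[Theorem A]{Val20}. It is generated by full copies of the two factors, and any pair of unitary $2$-functors on the factors which agree on the common $0$-cells extends to it. Let $\Rep(\G)^{\Sigma}$ be the $2$-category made of one copy of $\Rep(\G)$ at each $s\in\Sigma$.

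\begin{crl}\label{freeprod}
There is a unitary equivalence $\cE(\W)\simeq\cE(\F)*\Rep(\G)^\Sigma$. Thus $\Rep(\G\wr_*\F)$ is the corner of this free product at $0$.
\end{crl}
\begin{proof}
The universal property gives a unitary $2$-functor from the free product to $\cE(\W)$. It is faithful, as the units are irreducible. So by Theorem \ref{words} the reduced words are also irreducible and inequivalent in the free product, and they exhaust its irreducible objects by \eqref{fusion}. The functor is therefore bijective on classes of irreducible objects, hence an equivalence.
\end{proof}

\begin{rque}
For $\F=S_N^+$ with $N\ge4$, $\cE(\F)$ is the Temperley--Lieb $2$-category. Its irreducible objects are the irreducible representations $b^l$ of $SU_q(2)$, $q+q^{-1}=\sqrt N$, with $l$ even from a $0$-cell to itself and $l$ odd otherwise. The corner at $0$ is then the subcategory of $\Rep(\G*SU_q(2))$ generated by the $b\ot\alpha\ot b$. This is the monoidal equivalence of \cite{LT16}.
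\end{rque}

\section{Completely bounded maps on amalgamated free products}\label{seccb}

We return to the general setting of Subsection \ref{afp}. We first consider one inclusion $D\subset\cA\subset A\subset B(H)$, where $\cA$ is a dense $*$-subalgebra. We call $\cA$ \emph{regular} if $\varrho(b):a\Omega\mapsto ab\Omega$ is bounded for every $b\in\cA$.

\begin{defi}
A map $T:\cA\to\cA$ is \emph{admissible} if it is a completely bounded $D$-bimodule map, if $TE=ET=E$, and if the operators
\[S:a\Omega\mapsto T(a)\Omega,\qquad R:a\Omega\mapsto T^\dagger(a)\Omega\]
are bounded on $H$. Its \emph{defect} is the map $k_T:\cA\to B(H)$, $k_T(a)=T(a)-SaR^*$.
\end{defi}

The operators $S$ and $R$ commute with both actions of $D$. They commute with $e$ and are the identity on $D\Omega$. Hence $k_T$ is a $D$-bimodule map with adjointable values, and $k_T(a)e=0$. Since $k_T(a)^*=k_{T^\dagger}(a^*)$, we also have $ek_T(a)=0$. So $k_T$ takes its values in $B(H^\circ)$.

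\begin{defi}
Let $K\ge1$. An admissible map is \emph{$K$-tame} if $S$ and $R$ have norm less than $1$ on $H^\circ$ and if, on $H^\circ$,
\[\big\|(1-SS^*)^{-1/2}\,k_T(\cdot)\,(1-RR^*)^{-1/2}\big\|_\cb\le K.\]
\end{defi}

\subsection{Construction of tame maps}
For a map $k:\cA\to B(H)$ and positive operators $P,Q$, we write $k\prec(P,Q)$ if $k=U^*\pi(\cdot)V$ for a representation $\pi$ of $A$ and operators $U,V$ with $U^*U\le P$ and $V^*V\le Q$. We use four properties of this relation.
\begin{itemize}
\item If $\|k\|_\cb\le c$, then $k\prec(c,c)$. This is the factorization theorem for completely bounded maps \cite[Appendix B]{BO08}.
\item If $k\prec(P,Q)$, then $\pm Xk(\cdot)Y^*\prec(XPX^*,YQY^*)$.
\item If $k\prec(P,Q)$ and $k'\prec(P',Q')$, then $k+k'\prec(P+P',Q+Q')$.
\item If $k\prec(P,Q)$ with $P,Q$ invertible, then $\|P^{-1/2}k(\cdot)Q^{-1/2}\|_\cb\le1$.
\end{itemize}

\begin{prp}\label{taming}
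Let $\cA$ be regular. Let $(T_\nu)$ be a net of finite rank admissible maps such that $\|T_\nu\|_\cb\le C$, $\|S_\nu\|\le L$, $\|R_\nu\|\le L$, and $\|T_\nu(a)-a\|\to0$ for all $a\in\cA$. Then for all $0<r<1$ and $\epsilon>0$ there is a convex combination $T$ of the $T_\nu$ such that $rT+(1-r)E$ is $(C+\epsilon)$-tame.
\end{prp}
\begin{proof}
Note that $C\ge1$, since $T_\nu(1)=1$.

\emph{Step 1.} Let $p$ be the projection onto a finite dimensional subspace of $\cA\Omega$, let $q=1-p$, and let $\eta>0$. We claim that some convex combination $T$ satisfies
\begin{equation}\label{step1}
\begin{gathered}
\|(S-1)p\|,\ \|p(S-1)\|,\ \|(R-1)p\|,\ \|p(R-1)\|\le\eta,\\
\|k_T-qk_T(\cdot)q\|_\cb\le\eta.
\end{gathered}
\end{equation}
Let $(b_l\Omega)$ be an orthonormal basis of $pH$. For $a,b\in\cA$,
\[k_T(a)b\Omega=[\varrho(b),S]\,a\Omega+Sa(1-R^*)b\Omega.\]
Therefore
\[\|k_T(\cdot)p\|_\cb\le\sum_l\|[\varrho(b_l),S]\|+L\|p(R-1)\|.\]
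Passing to $T^\dagger$, the same bound holds for $\|pk_T(\cdot)\|_\cb$ with $S$ and $R$ exchanged.

The nets $S_\nu$ and $R_\nu$ are bounded and tend strongly to $1$. So $(S_\nu-1)p$, $p(S_\nu-1)$, $[\varrho(b_l),S_\nu]$ and their analogues for $R_\nu$ are finitely many bounded nets of compact operators tending to $0$ in the weak operator topology. They then tend weakly to $0$ in the Banach space of compact operators. By Mazur's theorem, one convex combination makes all of them as small in norm as we wish. Since $k_T-qk_Tq=k_Tp+pk_Tq$, the claim follows.

\emph{Step 2.} Fix an integer $M$. Below, $O(1/M)$ denotes an operator of norm at most $c/M$, with $c$ depending only on $C$ and $L$. We choose convex combinations $T_1,\dots,T_M$ and projections $0=p_0\le p_1\le\dots\le p_M$ onto finite dimensional subspaces of $\cA\Omega$, and write $q_j=1-p_j$. Given $p_{j-1}$, choose $T_j$ satisfying \eqref{step1} with $p=p_{j-1}$ and $\eta=1/M$. As $S_j$ and $R_j$ are compact, we can then choose $p_j\ge p_{j-1}$ such that $q_jS_j$, $S_jq_j$, $q_jR_j$ and $R_jq_j$ have norm at most $1/M$. With $f_j=p_j-p_{j-1}$, this gives
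\[S_j=p_{j-1}+f_jS_jf_j+O(1/M).\]
Put $T=\frac1M\sum_jT_j$ and $t=\frac1M\sum_jp_{j-1}$, so that $0\le t\le1$. The $f_j$ are mutually orthogonal, so a sum $\sum_jf_jX_jf_j$ has norm at most $\max\|X_j\|$. Hence
\begin{equation}\label{means}
\begin{gathered}
S=t+O(1/M),\qquad\frac1M\sum_jS_jS_j^*=t+O(1/M),\\
\frac1M\sum_jq_{j-1}S_jS_j^*q_{j-1}=O(1/M).
\end{gathered}
\end{equation}
The same estimates hold for $R$.

By the definition of the defect,
\[k_T(a)=\frac1M\sum_jk_{T_j}(a)+\frac1M\sum_j(S_j-S)a(R_j-R)^*.\]
Using \eqref{step1} for each $k_{T_j}$, we obtain
\begin{align*}
k_T(a)={}&\frac1M\sum_jq_{j-1}T_j(a)q_{j-1}-\frac1M\sum_jq_{j-1}S_jaR_j^*q_{j-1}\\
&+\frac1M\sum_j(S_j-S)a(R_j-R)^*+k'(a),
\end{align*}
with $\|k'\|_\cb\le1/M$. We bound each term for the relation $\prec$, writing only the first entry since the second is symmetric.
\begin{itemize}
\item The first term gives $\frac CM\sum_jq_{j-1}=C(1-t)$.
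\item The second term gives $O(1/M)$ by \eqref{means}, and the last gives $1/M$.
\item The third term gives $\frac1M\sum_jS_jS_j^*-SS^*=t-t^2+O(1/M)$.
\end{itemize}
Since $C\ge1$, we have $C(1-t)+t(1-t)\le C(1-t^2)$. Also $t^2=SS^*+O(1/M)$. So there is a scalar $\gamma=O(1/M)$ such that $\|S\|,\|R\|\le1+\gamma$ and
\[k_T\prec\big(C(1-SS^*)+\gamma,\ C(1-RR^*)+\gamma\big).\]

\emph{Step 3.} Let $T'=rT+(1-r)E$. On $H^\circ$ its operators are $rS$ and $rR$, and $k_{T'}(a)$ is the compression to $H^\circ$ of
\[rk_T(a)+(1-r)E(a)+r(1-r)SaR^*.\]
Using $C\ge1$ again,
\[rC(1-SS^*)+r\gamma+(1-r)+r(1-r)SS^*\le C(1-r^2SS^*)+\gamma.\]
For $M$ large we have $1-r^2SS^*\ge(1-r^2)/2$ and $\gamma\le\epsilon(1-r^2)/2$, and likewise for $R$. Then, on $H^\circ$,
\[k_{T'}\prec\big((C+\epsilon)(1-r^2SS^*),\ (C+\epsilon)(1-r^2RR^*)\big),\]
so $T'$ is $(C+\epsilon)$-tame.
\end{proof}

\subsection{Free products of tame maps}
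From now on $\cA=\cA_1*_D\cA_2\subset A$ acts on the Fock module $\cH$. Let $\cG_i\subset\cH$ be the closed span of the words whose last letter is in $H_i^\circ$, and let $\cH_i=\cH\ominus\cG_i$. Then
\[\cH=D\Omega\oplus\cG_1\oplus\cG_2,\qquad\cH=\cH_i\ot_DH_i,\qquad\cG_i=\cH_i\ot_DH_i^\circ.\]
We write $x^{[i]}$ for the compression of an operator $x$ to $\cH_i$. For $\xi\in\cH_i$, let $L_\xi:H_i\to\cH$ be the map $\zeta\mapsto\xi\ot\zeta$.

\begin{lem}\label{slices}
For a reduced product $x=a_1\cdots a_m$ with $a_s\in\cA_{i_s}^\circ$, we have on $\cH_i\ot_DH_i$
\begin{equation}\label{leibniz}
x=x^{[i]}\ot1+\sum_{s:\,i_s=i}L_{a_1\cdots a_{s-1}\Omega}\ a_s\ L^*_{a_m^*\cdots a_{s+1}^*\Omega}.
\end{equation}
Let $k$ be a completely bounded $D$-bimodule map from $\cA_i$ to the adjointable operators on $H_i$. Then
\[\tilde k(x)=x^{[i]}\ot k(1)+\sum_{s:\,i_s=i}L_{a_1\cdots a_{s-1}\Omega}\ k(a_s)\ L^*_{a_m^*\cdots a_{s+1}^*\Omega},\]
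together with $\tilde k(d)=d\ot k(1)$ for $d\in D$, defines a linear map on $\cA$ with $\|\tilde k\|_\cb\le\|k\|_\cb$.
\end{lem}
\begin{proof}
Each $\cA_j$ acts on the first letter of a word. So $a=a^{[i]}\ot1$ for $a\in\cA_j$ with $j\ne i$, and $a=a^{[i]}\ot1+L_\Omega aL_\Omega^*$ for $a\in\cA_i^\circ$. Substitute these expressions in $x$ and expand. If $i_s=i$ and $u\le s$, then $a_u^{[i]}\cdots a_{s-1}^{[i]}\Omega=a_u\cdots a_{s-1}\Omega$, and similarly for the adjoints of the letters to the right of $a_s$. So the terms with exactly one factor $L_\Omega a_sL_\Omega^*$ give the sum in \eqref{leibniz}. A term with two such factors contains the expectation of a nonempty reduced product, and vanishes. The remaining term has the form $y\ot1$. Compressing to $\cH_i\ot D\Omega$ shows that $y=x^{[i]}$.

By \eqref{leibniz}, $L_\xi^*xL_\eta\in\cA_i$ for all $x\in\cA$ and $\xi,\eta\in\cH_i$. By bimodularity,
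\[L_\xi^*\tilde k(x)L_\eta=k(L_\xi^*xL_\eta),\]
so $\tilde k$ is well defined. Since $D$ is finite dimensional, there is a family $(\xi_\lambda)$ in $\cH_i$ with $\sum L_{\xi_\lambda}L_{\xi_\lambda}^*=1$ strongly. The map $x\mapsto[L_{\xi_\lambda}^*xL_{\xi_\mu}]_{\lambda,\mu}$ is then a complete isometry, under which $\tilde k$ is $k$ applied entrywise.
\end{proof}

\begin{prp}\label{product}
If $T_1$ and $T_2$ are $K$-tame, then $\|T_1*T_2\|_\cb\le K$.
\end{prp}
\begin{proof}
Put $\Theta=T_1*T_2$ and $k_i=k_{T_i}$. Let $\Gamma_S$ be the contraction of $\cH$ which is the identity on $D\Omega$ and $S_{i_1}\ot\dots\ot S_{i_m}$ on the other summands. Define $\Gamma_R$ likewise. Then
\[\Gamma_S=\Gamma_S^{[i]}\ot S_i,\qquad\Gamma_Sx\Omega=\Theta(x)\Omega,\qquad\Gamma_Rx^*\Omega=\Theta(x)^*\Omega.\]
For $x\in\cA$, put
\[N(x)=\Theta(x)-\Gamma_Sx\Gamma_R^*,\qquad Z_i(x)=(\Gamma_S^{[i]}\ot1)\,\tilde k_i(x)\,(\Gamma_R^{[i]}\ot1)^*.\]
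Both $N(x)$ and its adjoint vanish on $D\Omega$, and $Z_i(x)$ is supported on $\cG_i$.

Let $x$ be a reduced product or an element of $D$. Insert $k_i(a)=T_i(a)-S_iaR_i^*$ in the formula for $\tilde k_i(x)$. By \eqref{leibniz} for $x$, the terms coming from $S_iaR_i^*$ contribute $-\Gamma_Sx\Gamma_R^*$ to $Z_i(x)$. By \eqref{leibniz} for $\Theta(x)$, the terms coming from $T_i(a)$ contribute
\[(\Gamma_Sx\Gamma_R^*)^{[i]}\ot1+\Theta(x)-\Theta(x)^{[i]}\ot1.\]
Hence, for every $x\in\cA$,
\begin{equation}\label{rec}
N(x)=Z_i(x)+N(x)^{[i]}\ot1\qquad(i=1,2).
\end{equation}

Let $\mathcal N$ be the $C^*$-algebra of adjointable operators of the form $0\oplus Y_1\oplus Y_2$ on $D\Omega\oplus\cG_1\oplus\cG_2$. For $Y\in\mathcal N$, let $\sigma(Y)\in\mathcal N$ act as $Y^{[i]}\ot1$ on $\cG_i=\cH_i\ot_DH_i^\circ$. Then $\sigma$ is a $*$-endomorphism of $\mathcal N$, and $\sigma^m(Y)$ vanishes on words of length at most $m$. So $\sigma^m(Y)\to0$ strongly. By \eqref{rec}, $N(x)$ belongs to $\mathcal N$ and $N(x)=Z(x)+\sigma(N(x))$, where $Z=Z_1+Z_2$. Iterating,
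\begin{equation}\label{series}
\Theta(x)=\Gamma_Sx\Gamma_R^*+\sum_{m\ge0}\sigma^m(Z(x)).
\end{equation}

By tameness, $k_i=K(1-S_iS_i^*)^{1/2}k_i'(\cdot)(1-R_iR_i^*)^{1/2}$, where $k_i'$ is a completely contractive $D$-bimodule map with values supported on $H_i^\circ$. By Lemma \ref{slices}, $Y=\tilde k_1'\oplus\tilde k_2':\cA\to\mathcal N$ is completely contractive. We have
\[Z(x)=K\,X_S\,Y(x)\,X_R^*,\qquad\text{where }X_S=\sum_i\Gamma_S^{[i]}\ot(1-S_iS_i^*)^{1/2}\in\mathcal N,\]
and $X_R$ is defined likewise. Restricting to each $\cG_i$, one sees that the operator $G=1-\Gamma_S\Gamma_S^*\in\mathcal N$ satisfies $G=X_SX_S^*+\sigma(G)$. Thus $\sum_m\sigma^m(X_SX_S^*)=1-\Gamma_S\Gamma_S^*$, and the same holds for $R$.

Now \eqref{series} writes $\Theta(x)$ as the product of the row $(\Gamma_S,\sqrt K\sigma^m(X_S))_{m\ge0}$, the diagonal operator $x\oplus\bigoplus_m\sigma^m(Y(x))$, and the adjoint of the analogous row for $R$. The middle factor is completely contractive in $x$. The square of the norm of the first row is
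\[\|\Gamma_S\Gamma_S^*+K(1-\Gamma_S\Gamma_S^*)\|\le K,\]
and similarly for the second row.
\end{proof}

\begin{thm}\label{cbap}
Let $\cA_1$ and $\cA_2$ be regular, and suppose that each carries a net of maps as in Proposition \ref{taming}, with the same constant $C$. For every finite set $F\subset\cA$ and every $\epsilon>0$, there is a finite rank map
\[\Psi=\sum_{m=0}^{m_0}\lambda^m\,(T_1*T_2)P_m\]
with $\|\Psi\|_\cb\le C+\epsilon$ and $\|\Psi(x)-x\|\le\epsilon$ for $x\in F$. Here $0<\lambda<1$, and $T_i$ is a convex combination of the given maps on $\cA_i$.
\end{thm}
\begin{proof}
For $|w|<1$, the map $E_i+w(\id-E_i)$ is admissible. On $H_i^\circ$ its operators are $S=w$ and $R=\bar w$, and its defect is the compression of $(1-w)(wa+E_i(a))$. It is therefore $\frac{|1-w|}{1-|w|}$-tame. Proposition \ref{product} gives
\[\Big\|\sum_mw^mP_m\Big\|_\cb\le\frac{|1-w|}{1-|w|},\]
which is the bound of Pytlik and Szwarc for free groups \cite{PS86}. By Cauchy's formula, $\|P_m\|_\cb\le s^{-m}\frac{1+s}{1-s}$ for every $0<s<1$. So for $0<r<1$ the series $\sum r^mP_m$ converges in the completely bounded norm, and its sum has norm at most $1$.

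The elements of $F$ involve finitely many letters. So we can choose $r<1$, and tails of the two nets, such that
\[\Big\|\sum_mr^{2m}(T_1*T_2)P_m(x)-x\Big\|\le\epsilon\]
for $x\in F$ and all convex combinations $T_1,T_2$ from these tails. By Propositions \ref{taming} and \ref{product}, we can choose them so that
\[\Theta=(rT_1+(1-r)E_1)*(rT_2+(1-r)E_2)=\sum_mr^m(T_1*T_2)P_m\]
has completely bounded norm at most $C+\epsilon/2$. Take $\Psi=\Theta\circ\sum_{m\le m_0}r^mP_m$ with $m_0$ large, and $\lambda=r^2$. It has finite rank because $D$ and the ranges of $T_1$ and $T_2$ are finite dimensional.
\end{proof}

For $C=1$, under the additional assumption that the $L^2$-norms also tend to $1$, this kind of statement is due to Ricard and Xu \cite[Proposition 4.11]{RX06}.

\section{Weak amenability for free wreath product quantum groups}

\begin{thm}\label{main}
Let $\G$ and $\F$ be compact quantum groups, with $\F$ acting on a finite dimensional $C^*$-algebra. Then
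\[\Lambda_\cb\big(\widehat{\G\wr_*\F}\big)=\max\big(\Lambda_\cb(\widehat\G),\Lambda_\cb(\widehat\F)\big).\]
\end{thm}
\begin{proof}
We use the notation of Section 3 and the identification of Theorem \ref{reduced}.

\emph{Upper bound.} Let $C$ be larger than the right hand side. Choose nets of finite rank multipliers $\theta_{1,\nu}$ of $\F$ and $\theta_{2,\nu}$ of $\G$, bounded by $C$ and tending pointwise to the identity. Put
\[U_{1,\nu}=(\id\ot\theta_{1,\nu})^\natural\ \text{ on }\cA_1,\qquad U_{2,\nu}=\id_D\ot\theta_{2,\nu}\ \text{ on }\cA_2.\]
By Lemma \ref{average} and the paragraph preceding it, these are equivariant finite rank $D$-bimodule maps with $\|U_{i,\nu}\|_\cb\le C$. They tend pointwise to the identity.

By Theorem \ref{reduced}, the norm of $H_1$ is equivalent to that of $L^2(M_n)\ot L^2(\F)$. Also $H_2=L^2(D)\ot L^2(\G)$. So $\cA_1$ and $\cA_2$ are regular. Multiplication by the $d_k$ and $d_k^*$ on either side is bounded on $H_1$, and $(T^\natural)^\dagger=(T^\dagger)^\natural$. Hence Lemma \ref{L2} shows that the $U_{i,\nu}$ and $U_{i,\nu}^\dagger$ are uniformly bounded on $H_i$.

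To obtain admissible maps, put $T_{i,\nu}=E_i+(\id-E_i)U_{i,\nu}(\id-E_i)$. These maps are still equivariant, of finite rank and, together with the $T_{i,\nu}^\dagger$, uniformly bounded on $H_i$. Moreover,
\[U_{i,\nu}-T_{i,\nu}=E_i(U_{i,\nu}-\id)+(\id-E_i)(U_{i,\nu}-\id)E_i.\]
We claim that this tends to $0$ in the completely bounded norm. For the second term, this holds because $D$ is finite dimensional. For the first term and $i=2$, we have $E_2U_{2,\nu}=\varepsilon(\theta_{2,\nu}(1))E_2$. For $i=1$, let $V$ be the span of the coefficients of finitely many irreducible representations of $\F$, chosen so that $D\subset M_n\ot V$. Let $\Pi$ be the spectral projection of $\cA_1$ onto $M_n\ot V$. By the orthogonality relations, $\Pi=(\id\ot h(c\,\cdot))\nabla$ for some $c\in\Pol(\F)$. So $\Pi$ is bounded, has finite rank and commutes with equivariant maps. Thus $E_1=\Pi E_1=E_1\Pi$, and
\[E_1(U_{1,\nu}-\id)=E_1(U_{1,\nu}-\id)\Pi\longrightarrow0.\]

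Theorem \ref{cbap} therefore applies to tails of the nets $(T_{i,\nu})$, with any constant $C'>C$. The resulting maps $\Psi$ on $\cA=M_n\ot\Pol(\W)$ are equivariant. Indeed, the $T_i$ are equivariant, $\nabla$ is multiplicative, and $\nabla(\cA_i^\circ)\subset\cA_i^\circ\ot\Pol(\W)$. It follows that
\[\theta(y)=(\tr\ot\id)\Psi(1\ot y)\]
is a finite rank multiplier of $\W$ with $\|\theta\|_\cb\le\|\Psi\|_\cb$. These multipliers tend pointwise to the identity, so $\Lambda_\cb(\widehat\W)\le C'$.

\emph{Lower bound.} Let $\theta$ be a finite rank multiplier of $\W$. It restricts to a multiplier of $\F$, and $C_r(\F)\subset C_r(\W)$. So $\Lambda_\cb(\widehat\F)\le\Lambda_\cb(\widehat\W)$. For $a\in\Pol(\G)$, put
\[\theta'(a)=(\tau\ot\id)\,E_{A_2}\big((\id\ot\theta)\rho(a)\big)\in\Pol(\G).\]
This map has finite rank, $\|\theta'\|_\cb\le\|\theta\|_\cb$, and $\theta'$ tends pointwise to the identity when $\theta$ does. The maps $\id\ot\theta$ and $E_{A_2}$ are equivariant, so they also commute with $(\id\ot\pi)\nabla:\cA\to\cA\ot\Pol(\G)$. By \eqref{cop}, the restriction of $(\id\ot\pi)\nabla$ to $\cA_2=D\ot\Pol(\G)$ is $\id_D\ot\Delta$. Hence $\theta'$ is a multiplier of $\G$, and $\Lambda_\cb(\widehat\G)\le\Lambda_\cb(\widehat\W)$.
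\end{proof}

\begin{crl}\label{perm}
For all compact quantum groups $\G$ and $\F$ and all $N\ge1$,
\[\Lambda_\cb\big(\widehat{\G\wr_*S_N^+}\big)=\Lambda_\cb(\widehat\G),\qquad\Lambda_\cb(\widehat\G*\widehat\F)=\max\big(\Lambda_\cb(\widehat\G),\Lambda_\cb(\widehat\F)\big).\]
\end{crl}
\begin{proof}
The dual of $S_N^+$ has constant $1$, by \cite{DFY14} for $N\ge4$ and by finiteness otherwise. The second formula is the case $B=\C$.
\end{proof}

\begin{crl}\label{groups}
If $\Gamma_1$ and $\Gamma_2$ are discrete groups with a common finite subgroup $\Gamma_0$, then
\[\Lambda_\cb(\Gamma_1*_{\Gamma_0}\Gamma_2)=\max\big(\Lambda_\cb(\Gamma_1),\Lambda_\cb(\Gamma_2)\big).\]
\end{crl}
\begin{proof}
The lower bound follows by restriction to subgroups. For the upper bound, take finitely supported Herz--Schur multipliers on $\Gamma_i$ tending pointwise to $1$. Averaging them over the double cosets of $\Gamma_0$ does not increase their norms. Redefining them to be $1$ on $\Gamma_0$ changes their norms by an amount tending to $0$. They are then admissible for $D=\C[\Gamma_0]\subset\C[\Gamma_i]$, and their $L^2$-norms are their supremum norms. The maps $\Psi$ of Theorem \ref{cbap} multiply each group element by a scalar, so they are finitely supported Herz--Schur multipliers.
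\end{proof}

\begin{exe}
Let $\Gamma_k$ be a lattice in $Sp(k,1)$, $k\ge2$. It has property (T), so the results based on the central ACPAP do not apply, and $\Lambda_\cb(\Gamma_k)=2k-1$ by \cite{CH89}. The dual of $\widehat\Gamma_k\wr_*S_N^+$ therefore has constant $2k-1$. In the Kac case this constant is an invariant of the von Neumann algebra \cite{KR99}. Hence the algebras $L^\infty(\widehat\Gamma_k\wr_*S_N^+)$, $k\ge2$, are pairwise non-isomorphic.
\end{exe}

We close with two questions which the arguments above leave open.

\begin{rque}
Theorem \ref{cbap} needs uniform $L^2$-bounds, which are automatic for multipliers by Lemma \ref{L2}. We do not know whether reduced free products of arbitrary $C^*$-algebras preserve the completely bounded approximation property.
\end{rque}

\begin{rque}
We have not treated the free wreath products amalgamated over a discrete quantum subgroup of $\widehat\G$, which are also defined in \cite{FT25}. One may ask whether Theorem \ref{main} holds for them when that subgroup is finite.
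\end{rque}

\end{document}
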